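\documentclass{amsart}
\usepackage{amsmath,amssymb}

\title[Skew-Shift Schr\"odinger Operators]{Absence of Absolutely Continuous Spectrum\\ for Skew-Shift Schr\"odinger Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\EE}{\mathbb E}
\newcommand{\UU}{\mathcal U}
\newcommand{\DD}{\mathcal D}
\newcommand{\BB}{\mathcal B}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\sfp}{\mathsf p}
\newcommand{\sfh}{\mathsf h}
\newcommand{\sfx}{\mathsf x}
\newcommand{\sfy}{\mathsf y}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Rot}{Rot}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
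\newtheorem{cor}{Corollary}
\newtheorem{defn}{Definition}

\begin{document}

\begin{abstract}
We study discrete Schr\"odinger operators whose potential is a function of the last coordinate of the skew-shift on $\T^d$, $d\ge2$. For every irrational frequency and every non-constant $C^1$ sampling function, we prove that the Lyapunov exponent is positive at almost every energy. Equivalently, there is no absolutely continuous spectrum. This applies to the potential $2\lambda\cos(2\pi n^2\alpha)$ for all $\lambda\neq0$ and all irrational $\alpha$. The proof is based on the stretching of Birkhoff sums over the skew-shift.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the spectral theory of Schr\"odinger operators driven by parabolic dynamics. We prove that the skew-shift model has positive Lyapunov exponent at almost every energy, however small the coupling constant and for every irrational frequency.

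Potentials generated by rotations and random potentials behave in opposite ways at small coupling. The almost Mathieu operator, with potential $2\lambda\cos 2\pi(y+n\alpha)$, has absolutely continuous spectrum for $|\lambda|<1$, whereas the Anderson model has positive Lyapunov exponent at every non-zero coupling. The \emph{skew-shift model}
\[
V(n)=2\lambda\cos2\pi\Big(y+nx+\binom n2\alpha\Big),\qquad \alpha\notin\mathbb Q,
\]
has zero entropy, but it has long been expected to fall on the random side. The problem of proving positivity of its Lyapunov exponent at small coupling is posed by Bourgain \cite[Chapter 15]{Bo:book}, Schlag \cite{Sch} and Damanik \cite{Da:survey}; see also the conjecture in the introduction of \cite{HLS:Weyl}.

For $|\lambda|>1$ positivity follows from Herman's subharmonicity argument \cite{He}, and for large $\lambda$ Bourgain, Goldstein and Schlag \cite{BGS} proved localization for most parameters. Much less is known at small coupling. Bourgain obtained positivity outside a set of energies of small measure, for frequencies which are small depending on $\lambda$ \cite{Bo:most}, and the existence of some point spectrum for a set of frequencies of positive measure \cite{Bo:det}. Kr\"uger proved positivity for most energies when the dimension of the skew-shift is large depending on $\lambda$ \cite{Kr:multi}, and treated a modified model related to CMV matrices \cite{Kr:explicit}. Han, Lemm and Schlag gave a finite-size criterion \cite{HLS:eff} and perturbative evidence based on Weyl sums \cite{HLS:Weyl}. Recently Shi and Wen \cite{SW} proved localization at all couplings, for almost all parameters, for the unbounded potential $\tan\pi(y+n^2\alpha)$, using algebraic properties of the tangent. To our knowledge, none of the published results excludes absolutely continuous spectrum for the cosine at small coupling.

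We exclude it for all $\lambda\ne0$ and all irrational $\alpha$. The cosine can be replaced by any non-constant $C^1$ function, and the quadratic phase by a polynomial of any degree $d\geq 2$. Our argument gives no lower bound on the exponent, and it leaves open positivity at \emph{every} energy.

The mechanism comes from the work of Avila, Forni and Ulcigrai \cite{AFU} on mixing time-changes of Heisenberg nilflows. They show that a function on which an invariant distribution of the skew-shift does not vanish has Birkhoff sums of size $\sqrt N$ on sets of definite measure, along a subsequence. These sums are therefore \emph{stretched} along the fibers in the $y$-direction. They also use the shear of the skew-shift to \emph{decouple} pieces of an orbit which are far apart in time.

We use both ideas. If the exponent vanishes on a set of positive measure, then at almost every energy in this set the transfer matrices of length $N$ are uniformly close to rotations, in suitable frames. The angle of rotation behaves like a Birkhoff sum. The relevant invariant distribution gives a non-zero holomorphic function of the energy, so at almost every such energy the angle is stretched by $\sqrt N$. On the other hand, Jensen's inequality for a Toeplitz determinant shows that the oscillation of the rotation along the fibers is controlled by that of the small deviation from a rotation. By decoupling, the latter is $o(\sqrt N)$. This is a contradiction.

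Several other ingredients have known sources. Renormalizing at almost every energy supplied by Kotani theory is the strategy of Avila and Krikorian \cite{AK} for one-frequency cocycles. The harmonic measure argument in \S\ref{sec:regular} is that of Breimesser and Pearson \cite{BP} (see also \cite{Re}), and the scaling limit there is close to those of \cite{ALS,ELS}. The determinant in \S\ref{sec:det} is essentially the constant in Widom's theorem on block Toeplitz matrices \cite{Wi}. We apply Herman's argument to it, in the variable $x$ rather than $y$.

\subsection*{Outline}
Section~\ref{sec:results} states the main result (Theorem~\ref{thm:main}) and the three theorems from which it follows. Section~\ref{sec:regular} shows that the transfer matrices are close to rotations, and Section~\ref{sec:renorm} compares different scales. The stretch of the angle is proved in Section~\ref{sec:stretch}. Section~\ref{sec:det} contains the determinant inequality and Section~\ref{sec:decoupling} the decoupling estimate. They are combined in Section~\ref{sec:end}.

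\section{Definitions and main results}\label{sec:results}

\subsection{Skew-shifts and Schr\"odinger cocycles}
Let $\T=\R/\Z$ and $e(t)=e^{2\pi it}$. For $d\ge2$ and $\alpha$ irrational, the \emph{skew-shift} is the minimal, uniquely ergodic map
\[
f(\omega_1,\dots,\omega_d)=(\omega_1+\alpha,\ \omega_2+\omega_1,\ \dots,\ \omega_d+\omega_{d-1})
\]
of $\T^d$. We write $\omega=(\omega',x,y)$ with $\omega'\in\T^{d-2}$, and $\omega+(\beta,\delta)=(\omega',x+\beta,y+\delta)$. The last coordinate of $f^n\omega$ has the form $y_n=y+nx+\tau_n(\omega')$, and
\begin{equation}\label{eq:shear}
f^n(\omega+(\beta,\delta))=f^n\omega+(\beta,\delta+n\beta).
\end{equation}
We denote by $\EE$ the Lebesgue integral on $\T^d$, by $\|\cdot\|_p$ the $L^p$ norms, and by $S_ng=\sum_{j=0}^{n-1}g\circ f^j$ the Birkhoff sums of $g$.

Given $v\in C^1(\T,\R)$, define $H_\omega$ on $\ell^2(\Z)$ by
\[
(H_\omega\psi)_n=\psi_{n+1}+\psi_{n-1}+v(y_n)\psi_n .
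\]
The \emph{transfer matrices} are
\[
A^z(\omega)=\begin{pmatrix}z-v(y)&-1\\1&0\end{pmatrix},\qquad
A^z_n=(A^z\circ f^{n-1})\cdots (A^z\circ f)\,A^z,
\]
and the \emph{Lyapunov exponent} is $L(E)=\lim n^{-1}\EE\log\|A_n^E\|$.

\subsection{Positivity of the exponent}

\begin{thm}[Positivity at almost every energy]\label{thm:main}
Let $d\ge2$, let $\alpha$ be irrational and let $v\in C^1(\T,\R)$ be non-constant. Then $L(E)>0$ for Lebesgue almost every $E\in\R$.
\end{thm}

\begin{cor}\label{cor:main}
Under the same assumptions:
\begin{enumerate}
\item for every $\omega\in\T^d$, the operator $H_\omega$ has no absolutely continuous spectrum;
\item for almost every $\omega$ and almost every boundary condition, the restriction of $H_\omega$ to the half-line $n\geq0$ has pure point spectrum with exponentially decaying eigenfunctions.
\end{enumerate}
\end{cor}

\noindent{\bf Examples.} Every real polynomial of degree $d\ge2$ with irrational leading coefficient equals $y_n$ modulo one, for suitable $\alpha$ and $\omega$. Thus part (1) applies to $2\lambda\cos(2\pi n^d\alpha)$ for all $\lambda\ne0$, all $d\geq2$ and all irrational $\alpha$. The theorem does not extend to all smooth functions on $\T^d$, since $2\lambda\cos2\pi\omega_1$ gives the almost Mathieu operator.

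\smallskip
\noindent{\bf Questions.}

a) Is $L(E)$ positive at every energy when $v(y)=2\lambda\cos2\pi y$?

b) Is $H_\omega$ localized on the whole line for typical $\alpha$ and $\omega$?

\subsection{Regular energies}
Let $\HH$ be the upper half-plane, with hyperbolic distance $\dist$. Matrices act by M\"obius transformations. For $z\in\HH$, the \emph{Weyl function} is $m(z,\omega)=\psi_0/\psi_{-1}$, where $\psi$ solves $H_\omega\psi=z\psi$ and is square summable at $-\infty$. It is a holomorphic map $\HH\to\HH$, and
\begin{equation}\label{eq:riccati}
m(z,f\omega)=A^z(\omega)\cdot m(z,\omega)=z-v(y)-1/m(z,\omega).
\end{equation}
Since $-1/m$ is an entry of a half-line resolvent, whose kernel decays exponentially, $m$ is $C^1$ in $\omega$, locally uniformly in $z$. We write $m_n(z)=m(z,f^n\omega)$ and
\[
U_N(z)=\sum_{n=1}^N\frac{\im z}{\im m_n(z)} .
\]

\begin{defn}\label{def:regular}
An energy $E\in\R$ is \emph{regular} if
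\begin{enumerate}
\item[(R1)] $\im z\,|\partial_zm|/\im m\to0$ uniformly in $\omega$, as $z\to E$ non-tangentially;
\item[(R2)] $U_N(E+i/N)$ is bounded uniformly in $N$ and $\omega$.
\end{enumerate}
\end{defn}

\begin{thm}[Regularity]\label{thm:regular}
Almost every point of $\ZZ=\{E\in\R:L(E)=0\}$ is regular.
\end{thm}

\subsection{The phase and its stretch}\label{sec:phase}
Fix $E\in\R$. Let $a_n^T$ be the first row of $A^E_n$, which is also the second row of $A^E_{n+1}$, and let $\Gamma_N=\sum_{n=0}^{N-1}a_na_n^T$. \emph{Throughout the paper $s\ge1$ is an integer and $M=2^s$.} Set
\[
w_s=M^{-1}(\det\Gamma_M)^{1/2}.
\]
Since $\det(a_na_n^T+a_{n+1}a_{n+1}^T)=1$, Minkowski's determinant inequality gives $w_s\ge1/2$. Define \emph{frames} $B_s=D_0D_1\cdots D_{s-1}$ by requiring that each $D_i(\omega)\in SL(2,\R)$ be symmetric and positive, and that
\[
B_s^T\Gamma_MB_s=Mw_sI .
\]
In these frames the transfer matrix has a polar decomposition
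\begin{equation}\label{eq:polar}
u_s:=(B_s\circ f^M)^{-1}A^E_MB_s=\Rot(\theta_s)\exp\Sym(r_s),
\end{equation}
where $\Rot(\theta)$ is the rotation by $\theta$ and
$\Sym(r)=\left(\begin{smallmatrix}\re r&\im r\\ \im r&-\re r\end{smallmatrix}\right)$.
The map $u_s$ is homotopic to a constant, so $\theta_s:\T^d\to\R$ and $r_s:\T^d\to\C$ are $C^1$ functions. We call $\theta_s$ the \emph{phase} and put $\zeta_s=e^{i\theta_s}$.

Oscillation along the fibers is measured by the $H^{1/2}$ seminorm
\[
[g]^2=\EE\sum_{l\in\Z}|l|\,|g^{[l]}|^2,\qquad g^{[l]}(\omega',x)=\int_\T g\,e(-ly)\,dy .
\]
Theorem~\ref{thm:main} results from the conflict between the next two statements.

\begin{thm}[Stretch of the phase]\label{thm:stretch}
If $v$ is non-constant, then for almost every regular energy $\limsup_{s}2^{-s/2}[\zeta_s]^2>0$.
\end{thm}

\begin{thm}[Absence of stretch]\label{thm:nostretch}
For every regular energy $\lim_s2^{-s/2}[\zeta_s]^2=0$.
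\end{thm}

\subsection{Conventions}
The letters $k,k'$ denote powers of two, $k\geq1$. Let $\Delta_hg=g(\cdot+(0,h))-g$. Let $\Pi_k$ multiply $g^{[l]}$ by $\chi_0(l/k)$, where $\chi_0$ is real, smooth, even, supported in $1/2\le|l|\le2$, and $\sum_k\chi_0(l/k)^2=1$ for integers $l\ne0$. By Parseval's identity,
\begin{equation}\label{eq:besov}
[g]^2\asymp\sum_kk\,\|\Pi_kg\|_2^2\asymp\sum_kk\sup_{|h|\le1/k}\|\Delta_hg\|_2^2 .
\end{equation}
In particular $[\,\cdot\,]$ obeys the usual bounds for products and Lipschitz compositions. It is invariant under composition with $f$. For a non-negative sequence $(b_s)$ we write
\[
\bar b_s=\sum_{i=1}^s2^{(s-i)/8}b_i .
\]
We will compare the scales $s$ and $s+t$. Constants in $\lesssim$ and $O(\cdot)$ may depend on $v$ and $E$, but not on $\omega$, $s$, $k$ or $t$. We write $\lesssim_t$ if they depend on $t$. The symbol $o(1)$ refers to $s\to\infty$ (or $N\to\infty$) with $t$ fixed, uniformly in $\omega$ and $k$.

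\section{Regular energies}\label{sec:regular}

In this section we prove Theorem~\ref{thm:regular}, and show that $r_s\to0$ at regular energies. We begin with two consequences of \eqref{eq:riccati}. First, $|m_n|^2=\im m_n/(\im m_{n+1}-\im z)$, so
\begin{equation}\label{eq:flux}
A_N^z\binom{m_0}{1}=m_0\cdots m_{N-1}\binom{m_N}{1},\qquad
|m_0\cdots m_{N-1}|^2\,\frac{\im m_N}{\im m_0}\ge e^{U_N(z)} .
\end{equation}
Second, $A^E(f^n\omega)\cdot m_n(z)=m_{n+1}(z)-(z-E)$ for real $E$. Hence, if $|z-E|\le\frac12\im m_n(z)$ for $1\le n\le N$, then
\begin{equation}\label{eq:drift}
\dist\big(A_n^E\cdot m_0(z),m_n(z)\big)\le2\,\frac{|z-E|}{\im z}\,U_N(z),\qquad n\le N .
\end{equation}

\subsection{Slow variation of the Weyl function}
Let $\mathfrak h(z,\cdot)$ be the harmonic measure of $\HH$ at $z$, and let $\varepsilon(z)=\mathfrak h(z,\R\setminus\ZZ)$.

\begin{lemma}\label{lem:slow}
If $\varepsilon(z)$ is small enough, then $\im z\,|\partial_zm|\lesssim\varepsilon(z)\im m$ for every $\omega$.
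\end{lemma}

\begin{proof}
Define $\tilde m$ like $m$, using the solution which is square summable at $+\infty$, and let $m^*$ be the complex conjugate of $\tilde m$. Then $m^*:\HH\to\HH$ is antiholomorphic. Kotani's theorem \cite{Ko,Si:Kotani,Da:Kotani} states that, for almost every $\omega$, the boundary values of $m$ and $m^*$ coincide and lie in $\HH$ almost everywhere on $\ZZ$.

For such $\omega$ and any Borel set $I$, the function $\mathfrak h(m(z),I)-\mathfrak h(m^*(z),I)$ is harmonic, is bounded by one, and has boundary value zero almost everywhere on $\ZZ$. So it is bounded by $\varepsilon(z)$. The quantity $\sup_I|\mathfrak h(w,I)-\mathfrak h(w',I)|$ is an increasing function of $\dist(w,w')$, comparable to it near zero. Thus $\dist(m(z),m^*(z))\lesssim\varepsilon(z)$. By continuity this holds for every $\omega$.

By Harnack's inequality the same bound holds on the disc of radius $\im z/2$ about $z$. After a real affine normalization $m(z)=i$, we get $|m-m^*|\lesssim\varepsilon(z)$ on this disc. Cauchy's formula for $\partial_zm(z)$ annihilates the antiholomorphic function $m^*$, and the lemma follows.
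\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
Lemma~\ref{lem:slow} gives (R1) at every density point of $\ZZ$. By Egorov's theorem, it suffices to prove (R2) almost everywhere on a compact set $\ZZ_0\subset\ZZ$ of positive measure on which $\varepsilon(E+i\eta)\to0$ uniformly as $\eta\to0$.

Let $G$ be the Green function of $\widehat\C\setminus\ZZ_0$. The function $G(\cdot,\infty)$ is, up to a constant, the logarithmic potential of the equilibrium measure, and it vanishes almost everywhere on $\ZZ_0$ by Frostman's theorem \cite{Ra}. Its vertical derivative is a Poisson integral of that measure, so it is bounded above almost every point. Hence almost every $E\in\ZZ_0$ is a density point of $\ZZ_0$ with $G(E+i\eta,\infty)\lesssim\eta$. Fix such an $E$.

Let $N$ be large, $\eta=1/N$, $z=E+i\eta$ and $U=U_N(z)$. We may assume $U\ge2$. Choose upper triangular $C_n\in SL(2,\R)$ with $C_n\cdot i=m_n(z)$. Then
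\[
Q(z')=C_N^{-1}A_N^{z'}C_0
\]
is a polynomial of degree $N$ in $z'$, and $\|Q(z)\|\ge e^{U/2}$ by \eqref{eq:flux}.

Let $E'\in\ZZ_0$ and $\rho=2+|E'-E|/\eta$. The Schwarz--Pick lemma gives $U_N(E'+i\eta)\le\rho^2U$. By Lemma~\ref{lem:slow}, $\im m_n(E'+i\eta')\ge(\eta'/\eta)^{1/2}\im m_n(E'+i\eta)$ for $\eta'\le\eta$. Therefore
\[
U_N(E'+i\eta')\le1/2\qquad\text{for }\eta'=\eta\,(2\rho^2U)^{-2}.
\]
We apply \eqref{eq:drift} at $E'+i\eta'$, and Schwarz--Pick again, to get
\[
\dist(Q(E')\cdot i,i)\le1+2\dist(z,E'+i\eta').
\]
So $\log\|Q(E')\|\le c\log(\rho U)$ on $\ZZ_0$, with an absolute constant $c$. The function
\[
z'\mapsto\log\|Q(z')\|-c\log\frac{|z'-\bar z|}{\eta}-NG(z',\infty)-c\,G(z',\bar z)
\]
is subharmonic and bounded above off $\ZZ_0$, with upper limit at most $c\log(3U)$ at each point of $\ZZ_0$. We apply the maximum principle at $z'=z$. Here $NG(z,\infty)\lesssim1$. Also $G(z,\bar z)\lesssim1$, because $\ZZ_0\cap[E-\eta,E+\eta]$ has measure at least $\eta$, hence capacity at least $\eta/4$. Thus $U/2\le c\log U+O(1)$, and $U$ is bounded.
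\end{proof}

\subsection{Convergence to rotations}
\emph{From now on $E$ is a regular energy.} For fixed $\kappa\ge2$, on which constants may depend, let
\[
\BB_N=\{z:\ |z-E|\le\kappa/N,\ \ \im z\ge1/(\kappa N)\}.
\]
Put $T_n(z)=(A_n^E)^{-1}A_n^z$ and $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. A direct computation gives
\begin{equation}\label{eq:T}
T_{n+1}(z)=\big(I+(z-E)Ja_na_n^T\big)T_n(z).
\end{equation}

\begin{lemma}\label{lem:rot}
The following hold uniformly in $\omega$, $z\in\BB_N$ and $n\le N$.
\begin{enumerate}
\item $\dist(m(z),m(E+i/N))=o(1)$, $\ \dist(m(z),i)=o(\log N)$, and $U_N(z)\asymp1$.
\item $\|A^E_n\|+\|T_n(z)\|\le N^{o(1)}$ and $\|T_{n+1}(z)-T_n(z)\|\le N^{-1+o(1)}$.
\item The functions $w_s$ are uniformly bounded, and $\|r_s\|_\infty\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first two claims of (1) follow by integrating (R1), and $U_N(z)\lesssim1$ then follows from (R2). For the lower bound, $\im m_n\,(\im m_{n+1}-\im z)\le1$, so one of any two consecutive $\im m_n$ is at most $2$. By (1) and \eqref{eq:drift},
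\begin{equation}\label{eq:bounded}
\dist(A_n^E\cdot m_0(z),m_n(z))\lesssim1,
\end{equation}
which gives $\|A_n^E\|\le N^{o(1)}$.

Choose $C\in SL(2,\R)$ with $C\cdot i=m_0(E+i/N)$, so that $\|C\|\le N^{o(1)}$. We have $|C^Ta_n|^2=1/\im(A^E_{n+1}C\cdot i)$. Hence \eqref{eq:bounded} and (R2) show that $\widehat\Gamma=N^{-1}C^T\Gamma_NC$ is bounded. In particular $w_s$ is bounded. By \eqref{eq:T},
\[
\|C^{-1}T_n(E+\lambda/N)C\|\le e^{O(|\lambda|)},\qquad \lambda\in\C,
\]
and (2) follows.

Take any sequence of pairs $(N,\omega)$ with $N\to\infty$. Along a subsequence, the functions $C^{-1}T_N(E+\lambda/N)C$ converge to an entire function $T(\lambda)$. By (1) and \eqref{eq:bounded} we may also assume that $(A_N^EC)^{-1}\cdot m_N(E+\lambda/N)$ converges to a constant $\mu\in\HH$ for all $\lambda\in\HH$, while $C^{-1}\cdot m_0(E+\lambda/N)\to i$. By \eqref{eq:riccati}, $T(\lambda)\cdot i=\mu$ for $\lambda\in\HH$, and so for all $\lambda$. Since $T(0)=I$, we get $\mu=i$. Then $T'(0)=J\lim\widehat\Gamma$ has the eigenvector $(i,1)^T$, which forces the real symmetric matrix $\lim\widehat\Gamma$ to be scalar.

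Now take $N=M$. The last conclusion says that $\dist(B_s\cdot i,m(E+i/M))\to0$ uniformly in $\omega$. Together with $\mu=i$, it gives $u_s\cdot i\to i$ uniformly, that is, $\|r_s\|_\infty\to0$.
\end{proof}

\section{Renormalization}\label{sec:renorm}

\subsection{Change of scale}
We call $\sigma_s=(\zeta_s,r_s,w_s)\in\C\times\C\times\R=\R^5$ the \emph{state} at scale $s$. Since $\Gamma_{2M}=\Gamma_M+(A_M^E)^T(\Gamma_M\circ f^M)A_M^E$, we have
\begin{equation}\label{eq:recursion}
2w_{s+1}D_s^{-2}=w_sI+(w_s\circ f^M)\,u_s^Tu_s,\qquad
u_{s+1}=(D_s\circ f^{2M})^{-1}(u_s\circ f^M)\,u_sD_s .
\end{equation}
Thus $D_s$ is a smooth function of $(r_s,w_s,w_s\circ f^M)$ which equals $I$ when $r_s=0$. In particular $D_s\to I$ uniformly. Define a unitary operator, depending on $s$, and twisted Birkhoff sums by
\[
\UU g=\bar\zeta_s^{\,2}\,g\circ f^M,\qquad R_n=\sum_{j=0}^{n-1}\UU^jr_s .
\]
For $j\in\Z$ we write $\UU^jg=c_j\,g\circ f^{jM}$, where $|c_j|=1$. The symbol $O_2$ denotes a smooth function of finitely many states $\sigma_s\circ f^{jM}$, independent of $s$, which vanishes to second order where all their $r$-components vanish. Its first derivatives are $o(1)$, by Lemma~\ref{lem:rot}.

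\begin{lemma}\label{lem:Phi}
Let $K=2^t$. There is a smooth map $\Phi_t$ such that
\[
\sigma_{s+t}=\Phi_t\big((\sigma_s\circ f^{jM})_{0\le j<2K}\big),
\]
and
\begin{gather*}
\zeta_{s+t}=\prod_{j<K}\zeta_s\circ f^{jM}+O_2,\qquad
w_{s+t}=\frac1K\sum_{j<K}w_s\circ f^{jM}+O_2,\\
r_{s+t}=\sum_{n<2K}\pi_nR_n+O_2 .
\end{gather*}
Here the $\pi_n$ are smooth functions of the $w$-components, and $|\pi_n|\lesssim1/K$. For large $s$, the derivative of $\Phi_t$ with respect to each of its $2K$ arguments has norm at most $2$, on a convex set containing all the values of these arguments.
\end{lemma}

\begin{proof}
The map $\Phi_t$ is obtained by iterating \eqref{eq:recursion}. The identities below are algebraic consequences of \eqref{eq:recursion}, so they hold for arbitrary values of the arguments. We have
\begin{equation}\label{eq:product}
u^{(n)}:=(u_s\circ f^{(n-1)M})\cdots u_s=\Rot\Big(\sum_{j<n}\theta_s\circ f^{jM}\Big)\big(I+\Sym(R_n)+O_2\big).
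\end{equation}
The matrix $D=D_s\cdots D_{s+t-1}$ is symmetric up to $O_2$, and
\[
D^T\Big(\sum_{n<K}(w_s\circ f^{nM})\,(u^{(n)})^Tu^{(n)}\Big)D=Kw_{s+t}I .
\]
This gives the formula for $w_{s+t}$. It also gives $D=I-\Sym(R)+O_2$, where $R$ is the average of $R_0,\dots,R_{K-1}$ with weights $w_s\circ f^{nM}$. Now use $u_{s+t}=(D\circ f^{KM})^{-1}u^{(K)}D$ and $R_{K+n}=R_K+\UU^KR_n$. We obtain the formula for $\zeta_{s+t}$, and we find that, up to $O_2$, $r_{s+t}$ is the weighted average of $R_K,\dots,R_{2K-1}$ minus $R$.

The main terms are polynomials in the $\zeta$-components and their conjugates, so they are defined for $|\zeta|\le1$. We extend the remainders to $|\zeta|\le1$ by radial cut-offs. On this convex domain each partial derivative has norm at most $1$ where the $r$-components vanish. The last claim follows by continuity.
\end{proof}

\subsection{A diffusive bound}
The shear yields square root cancellation in the $y$-derivative.

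\begin{prop}\label{prop:diffusive}
We have $\|\partial_y\sigma_s\|_2\le M^{1/2+o(1)}$ and $\|\partial_yA^E_n\|_2\le n^{1/2+o(1)}$.
\end{prop}

\begin{proof}
Let $\sfy_s=1+\|\partial_y\sigma_s\|_2$ and $\sfx_s=M^{-1}\|\partial_x\sigma_s\|_2$. By \eqref{eq:shear},
\begin{equation}\label{eq:dshear}
\partial_x(g\circ f^n)=(\partial_xg+n\,\partial_yg)\circ f^n .
\end{equation}
Lemma~\ref{lem:Phi} with $t=32$ gives $\sfx_{s+32}\le4\sfx_s+O(\sfy_s)$ for large $s$. Hence $\sfx_s\lesssim\bar\sfy_s$.

Now fix any $t$, and let $1\le j\le2K$, $r=r_s$ and $r'=r\circ f^{jM}$. By \eqref{eq:dshear} and integration by parts, which is valid for $C^1$ functions by approximation,
\begin{align*}
jM\,\EE(c_j\,\partial_yr'\,\partial_y\bar r)
&=\EE\big(c_j(\partial_xr'\,\partial_y\bar r-\partial_yr'\,\partial_x\bar r)\big)+O(M\sfx_s\sfy_s)\\
&=-\EE\big(r'(\partial_xc_j\,\partial_y\bar r-\partial_yc_j\,\partial_x\bar r)\big)+O(M\sfx_s\sfy_s).
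\end{align*}
The last integral is $\lesssim_t\|r\|_\infty M\bar\sfy_s^2$. So for large $s$
\[
|\langle\UU^j\partial_yr,\partial_yr\rangle|\lesssim\bar\sfy_s^2/j .
\]
The same computation with $c_j=1$ applies to $\theta_s$. Summing the correlations, for $n\le2K$ we get
\[
\Big\|\sum_{j<n}\UU^j\partial_yr_s\Big\|_2+\Big\|\sum_{j<n}(\partial_y\theta_s)\circ f^{jM}\Big\|_2\lesssim\sqrt{tK}\,\bar\sfy_s .
\]
Differentiate the formulas of Lemma~\ref{lem:Phi}. Derivatives which fall on $\pi_n$, $c_j$ or $O_2$ contribute $o(1)\sfy_s$. Hence $\sfy_{s+t}\lesssim\sqrt t\,2^{t/2}\,\bar\sfy_s$ for large $s$. Given $\delta>0$, choose $t$ so that $\sqrt t\,2^{-\delta t}$ is sufficiently small. By induction, $2^{-(1/2+\delta)s}\sfy_s$ is bounded.

Since $D_s\to I$, we get $\|B_s\|\le M^{o(1)}$ and $\|\partial_yB_s\|_2\le M^{1/2+o(1)}$. By \eqref{eq:polar} this proves the second bound for $n=M$. For general $n$, split $A_n^E$ according to the binary expansion of $n$ and use Lemma~\ref{lem:rot}(2).
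\end{proof}

\section{Stretch of the phase}\label{sec:stretch}

In this section we prove Theorem~\ref{thm:stretch}. Fix $\ell\ne0$ with $\hat v(\ell)\ne0$.

\subsection{An invariant distribution}
Let $W_N=\sum_{n=0}^{N-1}e(\ell y_n)$. For $g\in C^1(\T^d)$ define
\[
\DD(g)=\sum_{n\in\Z}\EE\big(g\,e(-\ell y_n)\big),\qquad
\|g\|_*=\sum_{\xi\in\Z}\Big\|\int_\T g^{[\ell]}e(-\xi x)\,dx\Big\|_{L^2(d\omega')} .
\]
For $d=2$, $\DD$ is one of the distributions of Katok \cite[\S11.6.1]{Ka} used in \cite{AFU}. Clearly $\DD(g\circ f)=\DD(g)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:star}
|\DD(g)|\le\|g\|_*\lesssim\|g\|_2+\big(\|g\|_2\|\partial_xg\|_2\big)^{1/2}.
\end{equation}
A function with the single frequency $(\xi,\ell)$ in $(x,y)$ has orthogonal iterates under $f$. This gives the first of the following relations, and the second is a direct computation:
\begin{equation}\label{eq:fejer}
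\|(S_Ng)^{[\ell]}\|_2\le\sqrt N\|g\|_*,\qquad
\frac{\EE(S_Ng\,\overline{W_N})}{N}=\sum_{|n|<N}\Big(1-\frac{|n|}N\Big)\EE\big(g\,e(-\ell y_n)\big).
\end{equation}

\begin{lemma}\label{lem:weyl}
There are infinitely many $s$ such that $\|W_M\|_4\lesssim\sqrt M$.
\end{lemma}

\begin{proof}
If $d\ge3$, integrate first in $x$ and $\omega_{d-2}$. Then $\EE|W_M|^4$ is at most the number of solutions of $n_1+n_2=n_3+n_4$, $n_1^2+n_2^2=n_3^2+n_4^2$, which is at most $2M^2$. If $d=2$, Parseval's identity for $|W_M|^2$ gives
\[
\EE|W_M|^4\le\sum_{|n|<M}\min\big(M^2,\|n\ell\alpha\|_{\T}^{-2}\big).
\]
Choose $M\le q<2M$, where $q$ is the denominator of a convergent of $\ell\alpha$. The points $n\ell\alpha$, $0\le n<q$, are $1/(2q)$-separated, so the sum is $O(M^2)$.
\end{proof}

Let $\varphi(z)=\log m(z,\cdot)$, with the principal branch, and
\[
F(z)=\DD(\varphi(z)).
\]
The series converges locally uniformly, so $F$ is holomorphic on $\HH$. By \eqref{eq:riccati}, $\varphi(z)\circ f=\log z-v(y)/z+O(|z|^{-2})$ in $C^1$ as $z\to i\infty$. Therefore
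\begin{equation}\label{eq:nonzero}
F(z)=-\hat v(\ell)/z+O(|z|^{-2}),\qquad\text{so that }F\not\equiv0 .
\end{equation}

\subsection{The phase as a Birkhoff sum}

\begin{lemma}\label{lem:compare}
For $z,z'\in\BB_M$ and $n\le M$, and a suitable choice of the additive constant in $\theta_s$,
\[
|S_n\varphi(z)-S_n\varphi(z')|\lesssim s,\qquad
|S_M\varphi(z)-i\theta_s|\lesssim s^2,\qquad
\|\partial_xS_M\varphi(z)\|_2\le M^{3/2+o(1)} .
\]
\end{lemma}

\begin{proof}
On the universal cover of $SL(2,\R)$, the function $\mathfrak j(A,w)=\log(A_{21}w+A_{22})$ is an additive cocycle. It is $1$-Lipschitz in $w\in\HH$ for the hyperbolic metric. Lift $A^E$ so that $\mathfrak j(A^E,w)=\log w$. The distances from $A^E(f^n\omega)\cdot m_n$ to $m_{n+1}$, $n<M$, have a bounded sum, as in \eqref{eq:drift}. Telescoping gives
\begin{equation}\label{eq:j}
S_n\varphi(z)=\mathfrak j(A^E_n,m_0(z))+O(1)=\mathfrak j(A_n^E,i)+o(s).
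\end{equation}
This proves the first bound. By \eqref{eq:polar}, $A^E_M$ is a product of $\Rot(\theta_s)$ and $2s+1$ bounded positive symmetric matrices. Since $\mathfrak j(\Rot(\theta),i)=i\theta$, and all intermediate points lie within distance $O(s)$ of $i$, the second bound follows.

For the third, we use the formula
\[
(A_n^z)^{-1}\partial_yA_n^z=-\sum_{j<n}T_j(z)^{-1}\,v'(y_j)Ja_ja_j^T\;T_j(z).
\]
The formula for $\partial_x$ has an extra factor $j$ in each term. At $z=E$ we have $T_j=I$, and Proposition~\ref{prop:diffusive} bounds these partial sums by $M^{1/2+o(1)}$ in $L^2$. Summation by parts and Lemma~\ref{lem:rot}(2) then give
\[
\|\partial_yA_M^z\|_2\le M^{1/2+o(1)},\qquad\|\partial_xA_M^z\|_2\le M^{3/2+o(1)} .
\]
By \eqref{eq:flux} and \eqref{eq:j}, the number
\begin{equation}\label{eq:exp}
\exp S_M\varphi(z)=(A^z_M)_{21}\,m+(A^z_M)_{22}
\end{equation}
has modulus $M^{o(1)}$, and so has its inverse. Differentiate $m\circ f^M=A^z_M\cdot m$. By \eqref{eq:flux} and Lemma~\ref{lem:rot}(1), the hyperbolic derivative of $w\mapsto A_M^z\cdot w$ at $m$ is at most $e^{-U_M(z)}\le\vartheta$, for a constant $\vartheta<1$. So $b_y=\|\partial_ym/\im m\|_2$ and $b_x=\|\partial_xm/\im m\|_2$ satisfy, by \eqref{eq:dshear},
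\[
b_y\le\vartheta b_y+M^{1/2+o(1)},\qquad b_x\le\vartheta b_x+Mb_y+M^{3/2+o(1)} .
\]
Hence $b_x\le M^{3/2+o(1)}$, and it remains to differentiate \eqref{eq:exp}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stretch}]
For $z,z'\in\BB_M$ let $g=\varphi(z')-\varphi(z)$ and $\tilde g=M^{-1}S_Mg$. By Lemma~\ref{lem:compare} and \eqref{eq:star},
\[
|F(z')-F(z)|=|\DD(\tilde g)|\le\|\tilde g\|_*\le M^{-1/4+o(1)} .
\]
Since $\kappa$ is arbitrary, $F$ has a non-tangential limit $F(E)$ at every regular energy. By the Lusin--Privalov theorem \cite[Chapter III]{Koo}, a holomorphic function on $\HH$ with non-tangential limit zero on a set of positive measure vanishes identically. No growth condition is needed. So \eqref{eq:nonzero} shows that $F(E)\ne0$ for almost every regular $E$. Fix such an energy.

Let $z_s=E+i2^{-s}$, and let $g_s,\tilde g_s$ be the functions above for the pair $z_s,z_{s+1}$. The difference $g_s-\tilde g_s$ is a coboundary, with transfer function $-M^{-1}\sum_{n<M}S_ng_s=O(s)$. The functions $\phi_s=\varphi(z_1)+\sum_{i<s}\tilde g_i$ form a Cauchy sequence for $\|\cdot\|_*$, and they satisfy
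\[
\DD(\phi_s)=F(z_s),\qquad S_M\phi_s=S_M\varphi(z_s)+O(s^2)=i\theta_s+O(s^2).
\]
By \eqref{eq:fejer}, and since $\|W_M\|_2=\sqrt M$,
\[
\|\theta_s^{[\ell]}\|_2\lesssim\sqrt M,\qquad M^{-1}\EE(i\theta_s\overline{W_M})\to F(E)\ne0 .
\]
H\"older's inequality gives
$|\EE(\theta_s\overline{W_M})|\le\|\theta_s^{[\ell]}\|_1^{1/2}\|\theta_s^{[\ell]}\|_2^{1/2}\|W_M\|_4$.
Thus $\|\theta_s^{[\ell]}\|_1\gtrsim\sqrt M$ along the sequence of Lemma~\ref{lem:weyl}.

Finally we pass from $\theta_s$ to $\zeta_s$, by a device from the theory of circle-valued $H^{1/2}$ maps \cite{BBM}. Since $i\,\partial_y\theta_s=\bar\zeta_s\,\partial_y\zeta_s$,
\[
|\ell\,\theta_s^{[\ell]}|=\Big|\sum_ll\,\zeta_s^{[l]}\,\overline{\zeta_s^{[l-\ell]}}\Big|\lesssim1+\sum_l|l|\,|\zeta_s^{[l]}|^2 .
\]
Integrating, we obtain $1+[\zeta_s]^2\gtrsim\sqrt M$ along the same sequence.
\end{proof}

\section{A determinant inequality}\label{sec:det}

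We turn to Theorem~\ref{thm:nostretch}. Set
\[
\sfp_s=1+[r_s]+[w_s],\qquad\sfh_s=\sfp_s+[\zeta_s].
\]
In this section we show that the oscillation of the phase is controlled by that of the other components of the state.

\begin{prop}\label{prop:det}
We have $\sfh_s\lesssim\bar\sfp_s$.
\end{prop}

For fixed $(\omega',x)$, regard matrix functions of $y$ as multiplication operators on $L^2(\T,\C^2)$. Let $P$ be the orthogonal projection onto the frequencies $l\ge0$. Counting matrix entries gives, for the Hilbert--Schmidt norm,
\begin{equation}\label{eq:HS}
\|Pg-gP\|_{HS}^2=\sum_l|l|\,\|g^{[l]}\|_{HS}^2 .
\end{equation}

\begin{lemma}\label{lem:jensen}
Let $X=P-(A_N^E)^{-1}PA_N^E$. Then $\EE\log|\det(I-X^2)|\ge0$.
\end{lemma}

\begin{proof}
If $v$ is approximated in $C^1$, then $X$ converges in Hilbert--Schmidt norm, uniformly in $(\omega',x)$. So the determinants converge uniformly. By the reverse Fatou lemma we may therefore assume that $v$ is a trigonometric polynomial.

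Compress each factor of $A_N^E$ to the frequencies $|l|\le n_0$, and let $g$ be the product of these finite matrices. Each factor has the block form $\left(\begin{smallmatrix}*&-I\\I&0\end{smallmatrix}\right)$. It has determinant one, and its inverse is the compression of the inverse. All the operators are banded and their commutators with $P$ are supported near $l=0$. Hence $X=P-g^{-1}Pg$ for large $n_0$. With $P'=I-P$,
\[
I-X^2=Pg^{-1}PgP+P'g^{-1}P'gP' .
\]
Let $I_+$ and $I_-$ be the sets of basis vectors with $l\ge0$ and $l<0$, and let $g_\pm$ be the corresponding principal minors of $g$. Jacobi's identity for the minors of the inverse gives $\det(I-X^2)=(g_+g_-)^2$.

Let $q=e(x)$ and $\Theta=\operatorname{diag}(q^l)$, the translation by $x$. Since $y_n=y+nx+\tau_n$,
\[
g=\Theta^{N-1}G_{N-1}\Theta^{-1}G_{N-2}\cdots\Theta^{-1}G_0,
\]
where the matrices $G_n$ have the above block form and do not depend on $x$. For a set $I$ of basis vectors, let $\Sigma(I)$ be the sum of their frequencies. By the Cauchy--Binet formula, $g_+$ is a sum over sets $I_1,\dots,I_{N-1}$ with the same cardinality as $I_+$. Each term is a product of minors of the $G_n$ times $\prod_nq^{\Sigma(I_+)-\Sigma(I_n)}$. Among these sets $I_+$ is the unique maximizer of $\Sigma$. So $g_+$ is a polynomial in $q$, and its constant term is $\prod_n(G_n)_+=1$. Likewise $g_-$ is a polynomial in $q^{-1}$ with constant term one. Jensen's inequality gives $\int\log|g_\pm|\,dx\ge0$.
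\end{proof}

\begin{lemma}\label{lem:operator}
Let $X=X_0+X_1$, where $X_0,X_1$ are Hilbert--Schmidt and $X_0$ is a self-adjoint contraction. Then
\[
\log|\det(I-X^2)|\le-\tfrac18\|X_0\|_{HS}^2+O(\|X_1\|_{HS}^2).
\]
\end{lemma}

\begin{proof}
Let $\delta(\lambda)$ be the distance from $\lambda\in\C$ to $[-1,1]$. We claim that
\[
\log|1-\lambda^2|\le-\tfrac14\re(\lambda^2)+O(\delta(\lambda)^2).
\]
If $|\lambda|^2\le3/2$, the left side is at most $-\re(\lambda^2)+\frac12|\lambda|^4\le-\frac14\re(\lambda^2)+\frac32(\im\lambda)^2$. Otherwise $|\lambda|\lesssim\delta(\lambda)$, and the claim is clear.

Sum over the eigenvalues $\lambda_j$ of $X$. Schur triangularization gives an orthonormal system with $\lambda_j=\langle X\psi_j,\psi_j\rangle$, so $\sum\delta(\lambda_j)^2\le\|X_1\|^2_{HS}$. By Lidskii's theorem \cite{Si:trace},
$\re\sum\lambda_j^2=\re\tr X^2\ge\frac12\|X_0\|_{HS}^2-3\|X_1\|^2_{HS}$.
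\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:det}]
Let $Y_s=B_s^{-1}PB_s-P$. Then
\[
Y_{s+1}=D_s^{-1}Y_sD_s+D_s^{-1}(PD_s-D_sP).
\]
We have $D_s\to I$ uniformly and $[D_s]\lesssim\sfp_s$. So \eqref{eq:HS} gives $\EE\|Y_s\|^2_{HS}\lesssim\bar\sfp_s^2$. The same bound holds for the operator $Y_s'$ defined with $B_s\circ f^M$.

Take $N=M$ in Lemma~\ref{lem:jensen}. By \eqref{eq:polar},
\[
B_s^{-1}XB_s=P-u_s^{-1}Pu_s+Y_s-u_s^{-1}Y_s'u_s=X_0+X_1,
\]
where we set $X_0=P-\Rot(-\theta_s)P\Rot(\theta_s)$. This is a difference of orthogonal projections, hence a self-adjoint contraction, and $\EE\|X_0\|^2_{HS}=2[\zeta_s]^2$. Since $u_s=\exp\Sym(\zeta_s^2r_s)\Rot(\theta_s)$, formula \eqref{eq:HS} yields
\[
\big(\EE\|X_1\|_{HS}^2\big)^{1/2}\lesssim\bar\sfp_s+[\zeta_s^2r_s]\lesssim\bar\sfp_s+\|r_s\|_\infty[\zeta_s].
\]
Lemmas~\ref{lem:jensen} and~\ref{lem:operator} now give $[\zeta_s]\lesssim\bar\sfp_s+o(1)[\zeta_s]$, as required.
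\end{proof}

\section{Decoupling}\label{sec:decoupling}

The goal of this section is the following inequality between scales.

\begin{prop}\label{prop:decoupling}
For each $t\ge1$ and all sufficiently large $s$,
\[
\sfp_{s+t}\lesssim2^{-t/2}\sum_{i=s}^{s+2t}\sfp_i+t^2\,\bar\sfh_s .
\]
\end{prop}

Let us first explain the idea. Because of the shear, distant iterates of a function with zero average on the fibers have disjoint Fourier supports. So $[R_n]$ is a multiple of $\sqrt n$, up to a boundary term. The multiple can be read off at a later scale, and the boundary term belongs to an earlier one. To carry this out we must know that, at $y$-frequency $k$, the function $r_s$ has $x$-frequencies of size at most about $Mk$.

\subsection{Regularity across the fibers}
Define
\[
\mu_s(\delta)=\delta+\sup_{|h|\le\delta}\|\Delta_h\sigma_s\|_2,\qquad
\nu_k^2=\sum_{k'\ge k}(k'/k)^{15/16}\,\bar\mu_s(1/k')^2 .
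\]
The dependence of $\nu_k$ on $s$ is omitted. We have $\mu_s(2\delta)\le2\mu_s(\delta)$ and $\bar\mu_s(1/k)\le\nu_k$. By \eqref{eq:besov} and Minkowski's inequality,
\begin{equation}\label{eq:nu}
\sum_kk\,\nu_k^2\lesssim\sum_kk\,\bar\mu_s(1/k)^2\lesssim\bar\sfh_s^2 .
\end{equation}
Write $\nabla_\beta g=g(\cdot+(\beta,0))-g$.

\begin{lemma}\label{lem:across}
If $\Lambda\ge1$ and $|\beta|\le1/(\Lambda Mk)$, then
\[
\|\nabla_\beta\Pi_kr_s\|_2\lesssim\Big(\frac{\log2\Lambda}{\Lambda}+\|r_s\|_\infty^{1/2}\Big)\nu_k,\qquad
\|\nabla_\beta\zeta_s\|_2\lesssim\nu_k .
\]
\end{lemma}

\begin{proof}
Increasing $\Lambda$, we may assume that $b:=M|\beta|=1/(\Lambda k)$. We claim that, for every bounded $g:\T^d\to\R^5$ with $y$-frequencies $|l|\le2k$,
\begin{equation}\label{eq:dual}
|\langle g,\nabla_\beta\sigma_s\rangle|\lesssim\frac{\log2\Lambda}{\Lambda}\,\nu_k\|g\|_2+\nu_k^2\|g\|_\infty .
\end{equation}
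The first bound follows by taking $g=(0,\Pi_k^2\nabla_\beta r_s,0)$. For the second, take $g=(\Pi^2\nabla_\beta\zeta_s,0,0)$, where $\Pi$ is a smooth even cut-off to $|l|\le2k$, equal to one for $|l|\le k$, and use $\|\zeta_s-\Pi\zeta_s\|_2\lesssim\mu_s(1/k)$.

\smallskip\noindent\emph{Step 1: expansion in differences along the fibers.}
Apply the mean value formula to $\Phi_{32}$. With $\sigma=\sigma_{s-32}$ and $M'=2^{s-32}$, \eqref{eq:shear} gives
\[
\nabla_\beta\sigma_s(\omega)=\sum_{j<2^{33}}Y_j(\omega)\Big(\nabla_\beta\sigma(f^{jM'}\omega)+\Delta_{jM'\beta}\,\sigma\big(f^{jM'}\omega+(\beta,0)\big)\Big).
\]
For $s$ above a fixed threshold, the matrices $Y_j$ have norm at most $2$. They are smooth functions of the states at scale $s-32$ along the orbits of $\omega$ and $\omega+(\beta,0)$. Hence $\|\Delta_\delta Y_j\|_2\lesssim\mu_{s-32}(|\delta|)$.

Iterate this formula down to the threshold. At depth $i\in32\Z$, $i>0$, we get at most $2^{33i/32}$ terms $Y\Delta_h\sigma'$. Here $|h|\asymp2^{-i}b$, and $\sigma'$ is $\sigma_{s-i}$ composed with a measure preserving map which commutes with translations in $y$. The coefficient $Y$ is a product of $i/32$ matrices as above, so
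\[
\|Y\|_\infty\le2^{i/32},\qquad\|\Delta_\delta Y\|_2\lesssim2^{i/32}\bar\mu_s(|\delta|).
\]
The terms which still contain $\nabla_\beta$ at the threshold add up to $O(M^{17/16}|\beta|)$. This is $\lesssim\bar\mu_s(1/k)/\Lambda$, because $\bar\mu_s(\delta)\gtrsim M^{1/8}\delta$. So they are acceptable in \eqref{eq:dual}.

\smallskip\noindent\emph{Step 2: a single term.}
Since $\Delta_{2h}=2\Delta_h+\Delta_h^2$, any function $g'$ satisfies
\[
\langle g',\Delta_h\sigma'\rangle=\tfrac12\langle g',\Delta_{2h}\sigma'\rangle-\tfrac12\langle\Delta_{-h}g',\Delta_h\sigma'\rangle .
\]
Take $g'=Y^Tg$, and double $h$ until it is comparable to $1/k$. We have
\[
\|\Delta_{\pm\delta}g'\|_2\lesssim2^{i/32}\big(k\delta\|g\|_2+\bar\mu_s(\delta)\|g\|_\infty\big),
\]
and the number of doublings is $O(i+\log\Lambda)$. Therefore
\begin{multline*}
|\langle g,Y\Delta_h\sigma'\rangle|\lesssim2^{i/32}\,2^{-i}b\,\Big(k\,(i+\log\Lambda)\,\mu_{s-i}(1/k)\,\|g\|_2\\
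+\|g\|_\infty\sum_{k\le k'\lesssim2^i/b}k'\,\bar\mu_s(1/k')\,\mu_{s-i}(1/k')\Big).
\end{multline*}

\smallskip\noindent\emph{Step 3: summation.}
Multiply by $2^{33i/32}$, use $\mu_{s-i}\le2^{-i/8}\bar\mu_s$, and sum over $i$. The first part contributes $\lesssim\Lambda^{-1}\log(2\Lambda)\,\bar\mu_s(1/k)\|g\|_2$. The second contributes
\[
\lesssim\|g\|_\infty\sum_{k'\ge k}bk'\,\bar\mu_s(1/k')^2\sum_{2^i\gtrsim bk'}2^{-i/16}
\lesssim\|g\|_\infty\sum_{k'\ge k}(bk')^{15/16}\bar\mu_s(1/k')^2 .
\]
Since $b\le1/k$, this proves \eqref{eq:dual}.
\end{proof}

\subsection{Almost orthogonality of the iterates}

\begin{lemma}\label{lem:orth}
Let $K=2^t$ and let $s$ be large depending on $t$. For all $k$ and all $n\le2K$,
\[
\|\Pi_kR_n\|_2\lesssim K^{-1/2}\|\Pi_kR_{K^2}\|_2+t^2\nu_k .
\]
\end{lemma}

\begin{proof}
Let $\rho=\Pi_kr_s$. The operator $\Pi_k$ commutes with composition with $f$. It is a convolution in $y$ with a rapidly decaying kernel at scale $1/k$, so
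\[
\|\Pi_k\UU^jr_s-\UU^j\rho\|_2\lesssim_t\|r_s\|_\infty\,\mu_s(1/k)=o(1)\nu_k,\qquad 0\le j\le K^2 .
\]
It therefore suffices to prove the inequality with $\sum_{j<n}\UU^j\rho$ in place of $\Pi_kR_n$.

Let $(\xi,l)$ be the frequencies dual to $(x,y)$, and call $\xi/(Ml)$ the \emph{slope}. By \eqref{eq:shear}, composition with $f^M$ increases the slope by one. Choose a smooth $\chi\ge0$, supported in $(-1,1)$, with $\sum_{i\in\Z}\chi(\cdot-i)=1$. For $|i|\le K^2$, let $\rho_i$ be obtained from $\rho$ by the multiplier $\chi(\xi/(Ml)-i)$. The multiplier taking $r_s$ to $\rho_i$ is a fixed smooth compactly supported function of $(\xi/(Mk),l/k)$. Hence $\|\rho_i\|_\infty\lesssim_t\|r_s\|_\infty=o(1)$. Also $\|\rho_i\|_2\le\|\rho\|_2\lesssim\nu_k$.

Average the square of the first bound of Lemma~\ref{lem:across} over $\beta$. For $1\le\Lambda\le K^2$ and large $s$, it shows that the part of $\rho$ with slopes of modulus at least $\Lambda$ has norm $\lesssim\Lambda^{-1}\log(2\Lambda)\nu_k$. Applying Cauchy--Schwarz on dyadic ranges of $i$, we obtain
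\begin{equation}\label{eq:pieces}
\sum_i\|\rho_i\|_2\lesssim\nu_k,\qquad
\sum_i|i|^{1/2}\|\rho_i\|_2\lesssim t^2\nu_k,\qquad
\Big\|\rho-\sum_i\rho_i\Big\|_2\lesssim\frac{t\,\nu_k}{K^2}.
\end{equation}

Next we claim that, for $|j|,|j'|\le2K^2$,
\begin{equation}\label{eq:orth}
\langle\UU^j\rho_i,\UU^{j'}\rho_{i'}\rangle=o(1)\,\nu_k^2\qquad\text{if }|(i+j)-(i'+j')|\ge3 .
\end{equation}
The inner product is the integral of $c_j\bar c_{j'}$ times the function
\[
(\rho_i\circ f^{jM})\,\overline{(\rho_{i'}\circ f^{j'M})},
\]
whose $L^2$ norm is $o(1)\nu_k$. The two factors of this function have slopes in disjoint closed intervals. So its frequencies satisfy $|\xi|/(Mk)+|l|/k\gtrsim_t1$. The part of $c_j\bar c_{j'}$ at such frequencies has $L^2$ norm
\[
\lesssim_t\sup_{|\beta|\le1/(Mk)}\|\nabla_\beta(c_j\bar c_{j'})\|_2+\sup_{|h|\le1/k}\|\Delta_h(c_j\bar c_{j'})\|_2\lesssim_t\nu_k,
\]
by \eqref{eq:shear} and the second bound of Lemma~\ref{lem:across}. This proves \eqref{eq:orth}.

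Let $\rho^0=\sum_i\UU^{-i}\rho_i$ and $n\le K^2$. The sum $\sum_{j<n}\UU^j(\rho_i-\UU^{-i}\rho_i)$ reduces to at most $2|i|$ distinct iterates of $\rho_i$, with signs. By \eqref{eq:orth} its norm is $\lesssim|i|^{1/2}\|\rho_i\|_2+o(1)\nu_k$. So \eqref{eq:pieces} gives
\begin{equation}\label{eq:boundary}
\Big\|\sum_{j<n}\UU^j\rho-\sum_{j<n}\UU^j\rho^0\Big\|_2\lesssim t^2\nu_k .
\end{equation}
Moreover $\|\rho^0\|_2\lesssim\nu_k$, and $\langle\UU^j\rho^0,\rho^0\rangle=o(1)\nu_k^2$ for $3\le|j|\le K^2$. Thus
\[
\Big\|\sum_{j<n}\UU^j\rho^0\Big\|_2^2=n\sum_{|j|\le2}\langle\UU^j\rho^0,\rho^0\rangle+O(\nu_k^2).
\]
Compare this identity for $n\le2K$ and for $n=K^2$, and apply \eqref{eq:boundary} to both.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:decoupling}]
Square the inequality of Lemma~\ref{lem:orth} and sum with weight $k$. By \eqref{eq:besov} and \eqref{eq:nu},
\[
[R_n]\lesssim K^{-1/2}[R_{K^2}]+t^2\bar\sfh_s,\qquad n\le2K .
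\]
In Lemma~\ref{lem:Phi} we have $|\pi_n|\lesssim1/K$ and $\|R_n\|_\infty=o(1)$. Hence
\[
\sfp_{s+t}\lesssim\max_{n<2K}[R_n]+\sfh_s\lesssim K^{-1/2}[R_{K^2}]+t^2\bar\sfh_s .
\]
It remains to bound $[R_{K^2}]$. Let $u=u^{(K^2)}$ be the product in \eqref{eq:product}, so that $u^Tu=I+2\Sym(R_{K^2})+O_2$. We also have
\[
u=(D\circ f^{K^2M})\,u_{s+2t}\,D^{-1},\qquad D=D_s\cdots D_{s+2t-1}=I+o(1).
\]
In the resulting expression for $u^Tu$, the rotation $\Rot(\theta_{s+2t})$ only conjugates a matrix $I+o(1)$. Hence
\[
[u^Tu]\lesssim[D]+[r_{s+2t}]+o(1)[\zeta_{s+2t}].
\]
Finally $[D]\lesssim\sum_{i=s}^{s+2t-1}\sfp_i$, and $[\zeta_{s+2t}]\lesssim_t\sfh_s$ by Lemma~\ref{lem:Phi}. So $[R_{K^2}]\lesssim\sum_{i=s}^{s+2t}\sfp_i+o(1)\sfh_s$.
\end{proof}

\section{Absence of stretch and positivity of the exponent}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:nostretch}]
Let $\Omega(\gamma)=\sum_s2^{-\gamma s}\sfp_s$. Proposition~\ref{prop:diffusive} gives
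\[
\sfp_s^2\lesssim1+\|\sigma_s\|_2\|\partial_y\sigma_s\|_2\le2^{(1/2+o(1))s}.
\]
So $\Omega(\gamma)$ is finite for $\gamma>1/4$. Let $1/4<\gamma\le1/3$. By Proposition~\ref{prop:det}, uniformly in $\gamma$,
\[
\sum_s2^{-\gamma s}\bar\sfh_s\lesssim\sum_s2^{-\gamma s}\sfh_s\lesssim\sum_s2^{-\gamma s}\bar\sfp_s\lesssim\Omega(\gamma).
\]
Multiply the inequality of Proposition~\ref{prop:decoupling} by $2^{-\gamma(s+t)}$ and sum over the values of $s$ for which it holds. Each $2^{-\gamma i}\sfp_i$ in the first sum receives a coefficient $\lesssim2^{(\gamma-1/2)t}$. We obtain
\[
\Omega(\gamma)\le C_t+C\big(2^{-t/6}+t^22^{-t/4}\big)\Omega(\gamma),
\]
where $C$ is independent of $t$ and $\gamma$, and $C_t$ is independent of $\gamma$. Fix $t$ so that the coefficient of $\Omega(\gamma)$ on the right is at most $1/2$. Then $\Omega(\gamma)\le2C_t$. Letting $\gamma\downarrow1/4$, monotone convergence gives $\sum_s2^{-s/4}\sfh_s<\infty$. In particular $[\zeta_s]=o(2^{s/4})$.
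\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorems~\ref{thm:stretch} and~\ref{thm:nostretch}, the set of regular energies has measure zero. By Theorem~\ref{thm:regular}, so has $\ZZ$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For almost every $\omega$, the absolutely continuous spectrum of $H_\omega$ is the essential closure of $\ZZ$ (the Ishii--Pastur--Kotani theorem, see \cite{Da:Kotani}). It is therefore empty. Last and Simon \cite{LS} proved that the absolutely continuous spectrum does not depend on $\omega$ when the dynamics is minimal and the sampling function is continuous. This gives (1).

For (2), the theorems of Oseledets and Fubini show that, for almost every $\omega$, at almost every energy there is a solution which decays exponentially at $+\infty$. By spectral averaging (see \cite{Da:Kotani}), the remaining null set of energies has zero spectral measure for almost every boundary condition. At spectrally almost every energy the solution satisfying the boundary condition is polynomially bounded, so it must be the exponentially decaying one.
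\end{proof}

\end{document}
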